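\documentclass{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{theorem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theorembodyfont{\upshape}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\newenvironment{pf}{\begin{trivlist}\item[]{\sc Proof.}}%
            {\nolinebreak $\Box$ \end{trivlist}}

\newcommand{\cc}{\mathbb C}
\newcommand{\qq}{\mathbb Q}
\newcommand{\zz}{\mathbb Z}
\renewcommand{\O}{\mathcal O}
\newcommand{\E}{\mathcal E}
\newcommand{\M}{\mathcal M}
\newcommand{\Q}{\mathcal Q}
\newcommand{\red}{{\rm red}}
\newcommand{\sn}{{\rm sn}}
\DeclareMathOperator\Pic{Pic}
\DeclareMathOperator\Ext{Ext}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\ch{ch}
\DeclareMathOperator\gr{gr}
\DeclareMathOperator\ord{ord}
\DeclareMathOperator\cone{cone}

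\title{Persistence of Curves on Calabi-Yau Threefolds\\ via Microlocal Geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy
\maketitle

\begin{abstract}
A curve class on a Calabi-Yau threefold is free if it has effective
representatives avoiding any given curve. We prove that every
connected component of the moduli space of stable one-dimensional
sheaves of free class and Euler characteristic one survives every small
deformation of the threefold. In Picard number one this covers all but
finitely many degrees. Nothing is assumed about the dimension, the
singularities or the virtual count of the component. The reason is that
its suitably twisted vanishing cycle cohomology is never zero. We also
give a criterion for sheaves of arbitrary rank.
\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

\subsubsection*{Virtual counts and existence}

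Let $X$ be a Calabi-Yau threefold and $M$ a connected component of a
projective moduli space of stable sheaves on $X$. We say that $M$ {\em
persists} if every neighbourhood of $M$ in the relative moduli space
over the Kuranishi space of $X$ maps onto a neighbourhood of the
origin.

The Donaldson-Thomas invariant of $M$ is constant under
deformation~\cite{Tho}, so $M$ persists if this number is not zero.
Behrend~\cite{Beh} identified it with a weighted Euler characteristic
of $M$. His formula also shows how easily the test fails for curves:
the invariant is zero whenever the sheaves in $M$ are line bundles on
smooth curves of positive genus. Moreover, curves really can
disappear. Wilson~\cite{Wil} observed that the rulings of a ruled
surface over an elliptic curve do so.

Our aim is to show that this never happens in sufficiently positive
classes. Call $\beta\in H_2(X,\qq)$ {\em free} if, for every curve
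$C\subset X$, some effective 1-cycle of class $\beta$ is disjoint from
$C$. This is a condition on the homology class only. The curves in a
given component need not move at all. Write $M_\beta(X)$ for the moduli
space of stable one-dimensional sheaves of class $\beta$ with $\chi=1$.

\begin{mainthm}\label{A}
If $\beta$ is free, every connected component of $M_\beta(X)$ persists.
\end{mainthm}

Here are some consequences.

\smallskip\noindent$\bullet$
If $X$ has Picard number one, every connected component of
$M_\beta(X)$ persists, for all but finitely many $\beta$
(Lemma~\ref{freeclasses}).

\smallskip\noindent$\bullet$
Let $X_t$ be any one-parameter deformation of $X$. Every integral curve
of free class is connected, through effective cycles on $X$, to a limit
of curves on the $X_t$.

\smallskip\noindent$\bullet$
For free $\beta$, the number of connected components of $M_\beta$
cannot drop under a small deformation of $X$.

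\smallskip
For sheaves of any rank, and curves of any class, we prove the
following.

\begin{mainthm}\label{B}
Let $M$ be a connected component of a moduli space of stable sheaves on
$X$, for a Hilbert polynomial whose values have no common factor. If
$M$ does not persist, it contains a sheaf $E$ such that
$\Ext^1(E,G)\neq0$ for every stable sheaf $G\notin M$ with the same
Chern character as $E$.
\end{mainthm}

In Picard number one we expect Theorem~\ref{A} to hold in the remaining
small degrees too, but we do not prove this. We also have no control
over the geometric genus of the surviving curves.

\subsubsection*{Vanishing cycles and microlocal geometry}

We replace the virtual count by the cohomology of the perverse sheaf
$\varphi_M$ of~\cite{BBDJS}, whose pointwise Euler characteristic is
Behrend's function. The proof has three steps.

First, the virtual canonical bundle of $M$ has a square root
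$$K^{1/2}=\lambda\otimes a^\ast\theta\,,$$
where $a:M_\red\to A$ is an Abel-Jacobi map, $\theta$ is ample on $A$,
and $\lambda$ is a determinant line bundle. For curves, $\lambda$ is
the class of the divisor of curves meeting a given curve of class
$\beta$. Freeness therefore provides sections.

Second, a lowest piece of the Hodge filtration of $\varphi_M$ is the
restriction of $K^{1/2}$ to a closed subscheme. Hence sections give
non-zero cohomology classes. We find a local system $\rho$ of finite
order on $M$ such that
\begin{equation}\label{nonzero}
H^0(M,\varphi_M\otimes\rho\otimes a^\ast L)\neq0
\end{equation}
for {\em every} rank one local system $L$ on $A$. In particular, after
such a twist, each component in a free class contributes to the
cohomology underlying the Gopakumar-Vafa theory of~\cite{MT}.

Third, if $M$ does not persist, these groups vanish for general $L$. We
follow the cohomology to finer and finer scales in the space of values
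of the Chern-Simons potential, and show that without a critical point
the process can neither stop nor go on forever. The Lagrangian property
of Behrend's cone localizes the problem to a single fibre of $a$.

\subsubsection*{Related work}

If $M$ is smooth, a first order deformation of $X$ defines a
holomorphic 1-form on $M$, whose zeros are the sheaves which deform;
see~\cite{HKKW} for ruled surfaces. Our argument can be seen as a
singular, all orders counterpart of the relation between zeros of
1-forms and twisted cohomology found by Green and Lazarsfeld~\cite{GL}.
The third step is what Novikov theory would predict, if there were a
global finite-dimensional potential.

The square root comes from a symmetric line bundle on $M\times M$, an
idea we take from~\cite{NO}. The subscheme in the second step is the
locus where Saito's minimal exponent is smallest, as in~\cite{SY}.
Section~\ref{charts} adapts constructions of~\cite{Joy,BBJ,BBDJS} to
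families; for exact algebraic families see~\cite{KKPS}. The third step
borrows from Sabbah's nearby cycles over higher-dimensional
bases~\cite{Sab} and Yomdin's near-critical values~\cite{Yom}.

\subsubsection*{Conventions}

A {\em Calabi-Yau threefold} is a smooth complex projective threefold
$X$ with $\omega_X\cong\O_X$ and $H^1(X,\O_X)=0$. Thus $H^3(X,\qq)$ is
the only odd cohomology group, and it is primitive. Polarizations
extend to all small deformations, and the Kuranishi space is smooth.

We fix a very ample class $H$ and a Hilbert polynomial whose values
have no common factor. Then semistable sheaves are stable, and their
moduli space is projective and fine, also in families. Throughout, $M$
is a connected component, $\E$ a universal sheaf, and $E_0\in M$ a base
point. We write $R\Hom$ for the relative complex along $X$.

Line bundles live on $M_\red$, unless we specify the seminormalization
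$M^\sn$. The latter is homeomorphic to $M$, and its functions are the
functions on the normalization which are constant on fibres. Sheaves
are taken in the analytic topology. A rank one local system of finite
order and its line bundle are denoted by the same letter.

\section{The virtual canonical bundle}

\subsection{A square root}

For a coherent sheaf $G$ on $X$ put
$$\lambda_G=\det R\Hom(\E,G)\,,\qquad \lambda=\lambda_{E_0}\,,\qquad
K=\det R\Hom(\E,\E)\,.$$
Let $\mu:H^3(X,\qq)\to H^1(M,\qq)$ be given by
$\mu(\gamma)=\int_X\ch_2(\E)\,\gamma$. It is a morphism of mixed Hodge
structures of type $(-1,-1)$.

\begin{prop}\label{root}
There are an abelian variety $A$, a morphism $a:M_\red\to A$ and an
ample line bundle $\theta$ on $A$, such that $a^\ast$ identifies
$H^1(A,\qq)$ with the image of $\mu$, and
$K\cong(\lambda\otimes a^\ast\theta)^{\otimes2}$.
\end{prop}
\begin{pf}
Write $M$ for $M_\red$. By Serre duality, the line bundle
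$\det R\Hom(\E_1,\E_2)$ on $M\times M$ is symmetric. It has the form
$(\lambda\boxtimes\lambda)\otimes\mathcal P$, with $\mathcal P$
symmetric and trivial on both axes through $E_0$. Its restriction to
the diagonal is $K$.

The bundle $\mathcal P$ defines $\kappa:M\to\Pic^0(M)$. The image is
proper, connected and contains $0$, so it generates an abelian
subvariety $B$. Let $A$ be the dual of $B$. The normalized universal
bundle on $M\times B$ defines $a:M\to A$, such that
$a^\ast:B\to\Pic^0(M)$ is the inclusion. In particular, $a(M)$
generates $A$, and $a^\ast$ is injective on $H^1$. By construction,
$\mathcal P$ is the pullback of the Poincar\'e bundle by
$a\times\kappa$.

Exchanging the factors gives $\kappa=\phi\circ a$, where
$\phi=\kappa^\ast:A\to\Pic^0(M)$. So $\phi$ is an isogeny onto $B$. It
is symmetric because $\mathcal P$ is, and is therefore the homomorphism
defined by a symmetric line bundle $\theta$ on $A$. The restriction of
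$\mathcal P$ to the diagonal is $a^\ast\theta^{\otimes2}$, which gives
the formula for $K$.

By Riemann-Roch, $c_1(\mathcal P)=\pm\sum\mu(e_i)\otimes\mu(e_i^\vee)$,
for dual bases of $H^3(X,\qq)$. The intersection form is non-degenerate
on the Hodge substructure $\ker\mu$. So this tensor is non-degenerate
on the image of $\mu$. Since $\phi$ is an isogeny, it is also the
pullback of a non-degenerate tensor on $H^1(A,\qq)$. Hence the two
subspaces agree, and $c_1(\theta)$ is, up to sign, the intersection
form on the Hodge substructure $H_1(A,\qq)\subset H^3(X,\qq)$. By the
Hodge-Riemann relations, $\theta$ or $\theta^{-1}$ is ample.

To find the sign when $A\neq0$, take a smooth projective curve $T\to M$
on which $a$ is not constant. The component
$\gamma\in H^1(T)\otimes H^3(X)$ of $\ch_2(\E)$ is a non-zero real
primitive class of type $(2,2)$ on $T\times X$. Riemann-Roch gives
$2\deg_T a^\ast\theta=\int\gamma^2>0$.
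\end{pf}

From now on, $K^{1/2}=\lambda\otimes a^\ast\theta$.

\begin{lem}\label{homologous}
If $\ch(G)=\ch(E_0)$ in $H^\ast(X,\qq)$, then
$\lambda_G\cong\lambda\otimes\rho\otimes a^\ast P_0$ on $M^\sn$, with
$\rho$ of finite order and $P_0\in\Pic^0(A)$.
\end{lem}
\begin{pf}
We use Deligne cohomology, defined for $M$ by a smooth proper
hypercover $M_\bullet$. The direct image of $\O^\ast_{M_\bullet}$ is
$\O^\ast_{M^\sn}$, so $\Pic(M^\sn)$ injects into
$H^1(M_\bullet,\O^\ast)=H^2_{\mathcal D}(M,\zz(1))$.

The rational Deligne class $\ch(G)-\ch(E_0)$ has zero Betti class, so
it is represented by some $z\in H^3(X,\cc)$. The product of such a
class with a Deligne class is computed by cup product with the
underlying Betti class. Riemann-Roch~\cite{Gil} thus shows that
$c_1(\lambda_G)-c_1(\lambda)$ is represented by a multiple of
$\mu(z)\in a^\ast H^1(A,\cc)$. So a power of
$\lambda_G\otimes\lambda^{-1}$ lies in the divisible group
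$a^\ast\Pic^0(A)$.
\end{pf}

\subsection{Sections}

\begin{defn}
We say that $M$ {\bf has enough sections} if, for every $E\in M$, there
are a sheaf $G$ with $\ch(G)=\ch(E)$ in $H^\ast(X,\qq)$ and a section
of $\lambda_G$ over $M^\sn$ which does not vanish at $E$.
\end{defn}

Suppose that $\ch(G)=\ch(E_0)$. Over the open set of those $E'\in M$
with $\Hom(E',G)=\Hom(G,E')=0$, the complex $R\Hom(\E,G)$ is locally a
map of vector bundles in degrees $1$ and $2$. Their ranks agree, as the
Euler form is skew. The determinant of this map is a section $s_G$ of
$\lambda_G$, non-zero exactly where $\Ext^1(E',G)=0$.

\begin{prop}\label{sections}
The component $M$ has enough sections in the following cases:

(i) for every $E\in M$ there is a stable $G\notin M$ with
$\ch(G)=\ch(E)$ and $\Ext^1(E,G)=0$,

(ii) $M\subset M_\beta(X)$, with $\beta$ free.
\end{prop}
\begin{pf}
In Case~(i), stability shows that $s_G$ is defined on all of $M$.

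Consider Case~(ii). The Chow variety of class $\beta$ has finitely many
irreducible components. So one of them has the property that, for any
given curve, its general member $\Gamma$ misses that curve. The
components $\Gamma_i$ of $\Gamma$ are general members of irreducible
families of integral curves with the same property. Such a family does
not lie in a surface, because a surface contains a curve meeting all of
its curves. So it has dimension at least two.

Choose $\Gamma=\sum\Gamma_i$ general (repetitions allowed), and
disjoint from the support of $E$. Let $G$ be a direct sum of line
bundles on the normalizations of the $\Gamma_i$, with $\chi(G)=1$. The
section $s_G$ is non-zero at $E$. It is defined outside the closed set
$M'$ of sheaves whose support contains some $\Gamma_i$.

Let $M^\nu$ be the normalization of $M_\red$, and $T$ an irreducible
component of $M^\nu$ or of $M^\nu\times_MM^\nu$. The support of a sheaf
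has finitely many components, whereas the $\Gamma_i$ vary in at least
two dimensions. So, for general $\Gamma$, the preimage of $M'$ has
codimension at least two in every $T$. Hence $s_G$ extends to $M^\nu$,
and its two pullbacks to $M^\nu\times_MM^\nu$ agree at all points. It
therefore descends to $M^\sn$.
\end{pf}

\begin{lem}\label{freeclasses}
If $\gamma$ is the class of a 1-cycle, $\gamma+mH^2$ is free for
$m\gg0$. If $X$ has Picard number one, all but finitely many effective
classes are free.
\end{lem}
\begin{pf}
There is a class in $K_0(X)$ with $c_1=0$ and $c_2=\gamma$. Write it as
$[V]-[\O(-l)^{\oplus k}]$, with $V$ a vector bundle of rank $r\geq2$.
Then $c_2(V(j))\equiv\gamma$ modulo $\zz H^2$. If $V(j)$ is globally
generated, the degeneracy locus of $r-1$ general sections represents
$c_2(V(j))$ and misses any given curve. The first claim follows, since
$H^2$ is free and sums of free classes are free. In Picard number one,
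there are finitely many classes of 1-cycles modulo $\zz H^2$.
\end{pf}

\section{Critical charts}\label{charts}

\subsection{The potential of a disappearing component}

Let $X_t$ be a deformation of $X$ over a germ $\Delta$ of a smooth
algebraic curve, with coordinate $t$ and relative volume form
$\Omega_t$. Let $\M$ be the open and closed part of the relative moduli
space with central fibre $M$. We say that $M$ {\em disappears} in this
family if $t^k=0$ on $\M$, for some $k$. Assume this.

Embed an open piece of $\M$ in $U\times\Delta$, with $U$ smooth and
ideal $I$. Let $\widehat\Omega^\bullet$ be the $I$-adic completion of
the de~Rham complex relative to $\Delta$, and
$$F^2=[I^2\to I\widehat\Omega^1\to\widehat\Omega^2\to\ldots]\,.$$
Up to canonical quasi-isomorphism, these complexes do not depend on the
embedding. By the Poincar\'e lemma~\cite[IV.1.1]{Har},
$\widehat\Omega^\bullet$ resolves $\cc[[t]]$. The symbol $d$ always
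denotes the differential along $U$.

\begin{prop}\label{potential}
There is a class $\omega\in H^1(M,F^2)$ such that

(i) near every point there are an embedding and a holomorphic function
$W$ on $U\times\Delta$, for which $\M=Z(dW)$ and $dW$ represents
$\omega$,

(ii) the image of $\omega$ in $H^1(M,\cc[[t]])$ is $\mu(\Omega_t)$.
\end{prop}
\begin{pf}
The derived moduli stack has a relative $(-1)$-shifted symplectic form,
obtained by integrating $\ch_2(\E)$ against $\Omega_t$, whose
underlying pairing is Serre duality~\cite[Theorems~2.5 and~2.12]{PTVV}.
Trivializing a determinant line bundle of weight one, we get a derived
scheme with truncation $\M$ and a closed 2-form of degree $-1$ on it.
Let $\omega$ be its image under the natural filtered map $r$ from the
derived de~Rham complex to $\widehat\Omega^\bullet$. Up to a constant,
which we absorb, (ii) holds by construction.

Near a point $E$, choose a semi-free model over $\O_{U\times\Delta}$
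which is minimal at $E$. Then $T_EU=\Ext^1(E,E)$. The generators $e_i$
of degree $-1$ are dual to a basis of $\Ext^2(E,E)$, and their
differentials $s_i$ generate $I$. The map $r$ is the identity on forms
on $U$, sends $de_i$ to $-s_i$, and kills all other generators. If
$\sum de_i\wedge\alpha_i$ is the part of the 2-form not involving the
$e_i$ themselves, $\omega$ is thus represented by a closed 1-form
congruent to $-\sum s_i\alpha_i$ modulo $I^2\widehat\Omega^1$. By Serre
duality, the $\alpha_i$ are a basis of $T_E^\ast U$. So the components
of this 1-form generate $I$ near $E$. Take a primitive, and approximate
it modulo $I^3$ by a holomorphic function $W$.
\end{pf}

We may add squares of new variables to $W$. Fix $n$ larger than the
dimensions of all tangent spaces of $M$. A {\em chart} is a pair
$(U,W)$ as in~(i), with $\dim U=n$ and $W=0$ on $M_\red$. We write
$$W=W_0+tg+O(t^2)\,.$$

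Under any map over $\Delta$ extending the identity of $\M$, the
potentials of two charts agree modulo $I^2+\cc[t]$. (Note that
$t^{2k}\in I^2$.) In particular, $g$ is a multivalued holomorphic
function on $M_\red$, whose periods are, up to sign, the coefficient of
$t$ in $\mu(\Omega_t)$.

On an open set where $\mu(\Omega_t)$ vanishes, $\omega$ comes from a
class in $H^0(\widehat\Omega^\bullet/F^2)$. There we can adjust the
potentials by polynomials in $t$, so that they agree modulo $I^2$. We
then call the charts {\em normalized}.

\subsection{Gluing}\label{gluing}

An {\em isomorphism} of normalized charts is a germ of biholomorphism
$\sigma$ over $\Delta$, which is the identity on $\M$ and satisfies
$W'\circ\sigma=W$. An {\em isotopy} is a path of isomorphisms.

\begin{lem}\label{moser}
Any two normalized charts at $p\in M$ are isomorphic. The Jacobian
determinant of an automorphism is $\pm1$ on $M_\red$. Both signs occur,
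and the automorphisms with sign $+1$ are isotopic to the identity.
\end{lem}
\begin{pf}
Choose coordinates on $U$, and let $h$ be the Hessian of $W$ at $p$.
For a symmetric matrix $q$ of holomorphic germs, put
$W_q=W+q(\nabla W,\nabla W)$. Then $\nabla W_q=T_q\nabla W$, with
$T_q(p)=1+2hq(p)$. Call $q$ admissible if this matrix is invertible.
Along a path of admissible $q$, the vector field
$-{}^tT_q^{-1}\,\dot q\,\nabla W$ has coefficients in $I$, and its flow
trivializes the family $W_q$.

Given two charts, extend the identity of $\M$ to a biholomorphism
$\sigma$ over $\Delta$. Then $W'\circ\sigma=W_q$ for some $q$. The
Hessian $h+2hqh$ has the same rank as $h$, so $q$ is admissible. Since
$zq$ is admissible for all but finitely many $z\in\cc$, the first claim
follows.

A loop of admissible matrices based at $0$ has a holonomy, which is an
automorphism. Homotopic loops have isotopic holonomies. The admissible
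matrices have the homotopy type of the space of non-degenerate
quadratic forms on $T_pU/\ker h$, so loops are classified by the
winding number of $\det T_q(p)$. As $h\neq0$, we may take coordinates
in which $W=W^\flat+y^2$, with $W^\flat$ independent of $y$. The loop
$W^\flat+e^{2\pi is}y^2$ has winding number one, and its holonomy is
the reflection in $y$.

Now let $\sigma(x)=x+B\nabla W$ be an automorphism, and
$\sigma_z(x)=x+zB\nabla W$. Taylor's formula gives
$W\circ\sigma_z=W_{q_z}$, with $q_0=0$. Subtracting $zq_1$, we may
assume $q_1=0$ too. Comparing Hessians gives
$\det T_{q_z}(p)=\delta(z)^2$, where $\delta(z)=\det d\sigma_z(p)$. So
$\delta(1)=\pm1$. Join $0$ to $1$ by a path avoiding the zeros of
$\delta$. Then $q_z$ describes a loop, whose winding number is even if
$\delta(1)=1$. Composing $\sigma_z$ with the flow along this loop gives
an isotopy from the identity to the product of $\sigma$ and the
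holonomy. For even winding number, the holonomy is isotopic to the
identity.
\end{pf}

All of this applies equally when $\Delta$ is a point, whether or not
$M$ persists. The charts $(U,W_0)$ then define the usual d-critical
structure on $M$~\cite{Joy}. By~\cite[Theorem~3.18]{BBBJ}, there are
isomorphisms $K\cong\omega_U^{\otimes2}|_{M_\red}$, compatible with
isomorphisms of charts. {\em Orient} each chart by a square root
$K^{1/2}\cong\omega_U|_{M_\red}$. By Lemma~\ref{moser}, orientation
preserving isomorphisms exist locally and are unique up to isotopy.

This gives the following gluing principle. We shall attach to every
chart perverse sheaves on $U$ or $U\times\cc$, with support over $M$.
They are built from $W$ by operations which commute with isomorphisms
of charts and with taking the product with $[0,1]$. An isotopy
therefore induces an isomorphism of their pullbacks to the product with
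$[0,1]$. This pullback is fully faithful, so isotopic isomorphisms
induce the same map. Perverse sheaves form a stack. Hence {\em these
sheaves, and all natural isomorphisms between them, glue.}

\subsection{The lowest Hodge piece}

The perverse sheaves of vanishing cycles of the functions $W_0$ glue to
the sheaf $\varphi_M$. It underlies a graded-polarizable mixed Hodge
module, on which the semisimple part of the monodromy
acts~\cite[Theorem~6.9]{BBDJS}.

\begin{prop}\label{hodge}
There is a point $E\in M$ with the following property. If $L$ is a rank
one local system of finite order on $M$, and $K^{1/2}\otimes L$ has a
section over $M^\sn$ which is non-zero at $E$, then
$H^0(M,\varphi_M\otimes L)\neq0$.
\end{prop}
\begin{pf}
We use Saito's microlocal $V$-filtration~\cite{Sai2,MSS}. It is a
discrete decreasing filtration $\widetilde V^\alpha\O_U$ by coherent
ideals, canonically attached to $W_0$, whose jumps are positive
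rational numbers. The filtered $\mathcal D$-module of vanishing cycles
is a sum of monodromy eigenmodules $\varphi^\gamma$, for
$\gamma\in(0,1]$, and in the right module convention
$$\gr^F_j\varphi^\gamma=
\omega_U\otimes\gr_{\widetilde V}^{\gamma+j}\O_U\,,$$
up to a shift of $F$ depending only on $n$ and $\gamma$.

Let $\alpha=\gamma+j$ be the smallest jump occurring anywhere on $M$.
Then $\gr_{\widetilde V}^\alpha\O_U=\O_Z$, for a closed subscheme $Z$,
which is non-empty in some chart. So the lowest Hodge piece
$\mathcal G$ of $\varphi_M^\gamma$ is $\omega_U|_Z$ in every chart. It
is also the lowest graded piece of the de~Rham complex, placed in
degree zero.

Since $\nu:M^\sn\to M$ is a finite homeomorphism, $\varphi_M$ is the
direct image of a mixed Hodge module on $M^\sn$. The graded de~Rham
complex commutes with this direct image. Hence $\nu_\ast\O$ acts on
$\mathcal G$, and we get a ring homomorphism
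$\nu_\ast\O\to\mathcal{E}nd(\mathcal G)=\O_Z$. Thus $Z$ is a closed
subscheme of $M^\sn$. The gluing maps preserve orientations, so
$\mathcal G=K^{1/2}|_Z$.

The Hodge spectral sequence of a graded-polarizable mixed Hodge module
on a projective variety degenerates~\cite[Theorem~2.14]{Sai1}. Applied
on a finite \'etale cover trivializing $L$, this gives an injection
$$H^0(Z,K^{1/2}\otimes L)\hookrightarrow H^0(M,\varphi_M\otimes L)\,.$$
Any point $E\in Z$ has the required property.
\end{pf}

\section{Microlocal geometry}

Assume that $M$ disappears in the family $X_t$. Then $t^k\in I$, so
locally
\begin{equation}\label{gradient}
|dW|\geq\text{const}\cdot|t|^k\,.
\end{equation}
By Griffiths transversality and Proposition~\ref{root}, the periods of
$g$ are those of $a^\ast\eta$, for a holomorphic 1-form $\eta$ on $A$.
As $M$ is compact and connected, $g$ is the pullback of a primitive of
$\eta$.

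\begin{thm}\label{vanishing}
Let $\rho$ be a local system on $M$. There is a dense Zariski open
subset of $H^0(A,\Omega^1_A)$, independent of the family, such that if
$\eta$ lies in it, then
$$H^\ast(M,\varphi_M\otimes\rho\otimes a^\ast L)=0$$
for a general rank one local system $L$ on $A$.
\end{thm}

The proof takes up the next three subsections. There $t$ is real and
positive, and we omit the shifts which make our complexes perverse.

\subsection{The sheaf attached to a disc}

For a continuous family of maps $h_t:U\to T$ to a manifold, let
$\Gamma\subset U\times T\times(0,\epsilon)$ be the graph. Put
$\Psi(h)=i^\ast Rj_\ast\cc_\Gamma$, where $j$ and $i$ are the
inclusions of $t>0$ and $t=0$ into $U\times T\times[0,\epsilon)$.

Open direct image and restriction to a hypersurface only add limits of
covectors, modulo the conormal direction, to the
microsupport~\cite[6.3.1, 6.4.4]{KS}. So if $h$ is smooth near a point
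of $U\times T\times0$, we have there
\begin{equation}\label{ss}
|h_t^\ast\zeta|\geq C|\zeta|\ \text{for all $\zeta$}
\quad\Longrightarrow\quad
SS(\Psi(h))\subset\{(\xi,\zeta):|\xi|\geq C|\zeta|\}\,,
\end{equation}
where $\xi$ and $\zeta$ are covectors along $U$ and $T$.

Let $c$ be a finite linear combination of positive rational powers of
$t$, and let $b\geq0$ be rational. We think of $(c,b)$ as the disc with
centre $c$ and radius $t^b$. For a normalized chart, define
$$Q_{c,b}=\Psi\Big(\frac{W-c}{t^b}\Big)\,,\qquad
Q^\natural_{c,b}=\cone\big(p^\ast Rp_\ast Q_{c,b}\to Q_{c,b}\big)$$
on $U\times\cc$. Here $p$ is the projection to $U$, and $u$ will be the
coordinate on $\cc$. The second operation is the projector familiar
from Katz's additive convolution.

If $e$ clears all denominators, $Q_{c,b}$ is the nearby cycle complex,
for the function $t^{1/e}$, of the hypersurface $W=c+t^bu$, which is
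smooth for $t\neq0$. So it is perverse, and extends constructibly to
$U\times\mathbb P^1$. The complex $Rp_\ast Q_{c,b}$ lies in perverse
degrees $-1$ and $0$, and the pullback of the part in degree $-1$
injects into $Q_{c,b}$ (see \cite[4.2.6]{BBD} and \cite[10.3.17]{KS}).
Hence $Q^\natural_{c,b}$ is perverse. It satisfies
$Rp_\ast Q^\natural_{c,b}=0$, and has the same vanishing cycles in $u$
as $Q_{c,b}$.

From (\ref{ss}) we read off the following.

\begin{lem}\label{support}
Suppose $|dW|\geq\text{\rm const}\cdot t^m$ near $x\in U$. If $b\geq m$,
then $\varphi_uQ_{c,b}=0$ near $x$. If $b>m$, then $Q_{c,b}$ is
constant in $u$ near $x$, and so $Q^\natural_{c,b}=0$ near
$x\times\cc$.
\end{lem}

In particular, for $b>0$ the sheaf $Q^\natural_{c,b}$ is supported over
$M$. By Section~\ref{gluing}, it is defined globally over any open
subset of $M$ with normalized charts. Note also that
$\varphi_uQ_{0,0}=\varphi_M$.

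\subsection{The fundamental lemma on annuli}

Fix a closed ball $N\subset U$. Call $b$ {\em exceptional} for $c$ if
there is a convergent Puiseux arc $x(t)$, with $x(0)\in N$, along which
$$\ord(W-c)=b\leq\ord dW\,.$$

We will use the following fact twice~\cite{Tei,Kur}. In a bounded
subanalytic family of compact sets, there is a number $\Lambda$ such
that every member has at most $\Lambda$ connected components, and any
two points of a component are joined inside it by a path of length at
most $\Lambda$. Let $N'\subset U$ be a closed ball slightly larger than
$N$.

\begin{lem}\label{finite}
Each $c$ has finitely many exceptional exponents.
\end{lem}
\begin{pf}
Consider the sets $\{x\in N':|dW|\leq C|W-c|\}$, with parameters $t$
and $1/C$. On each component, $\log|W-c|$ varies by at most $C\Lambda$.
Given finitely many arcs with different exceptional exponents, fix $C$
large and let $t\to0$. The arcs end up in different components, so
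there are at most $\Lambda$ of them.
\end{pf}

Write $\psi_\infty$ for nearby cycles as $u\to+\infty$ along the real
axis.

\begin{lem}\label{annulus}
If $c$ has no exceptional exponent in the open interval $(b,b')$, there
is a natural isomorphism
$$\varphi_uQ_{c,b}\cong\psi_\infty Q^\natural_{c,b'}$$
over the interior of $N$.
\end{lem}
\begin{pf}
Put $w=W-c$, $u=w/t^b$ and $v=t^{b'}/w$. By curve selection and the
hypothesis, $|w|/|dW|\to0$, uniformly on $N$, as $(u,v)\to0$. By the
{\L}ojasiewicz inequality, there is $\epsilon>0$ with
\begin{equation}\label{loj}
|w|/|dW|\leq\text{const}\cdot(|u|^\epsilon+|v|^\epsilon)
\end{equation}
for small $(u,v)$.

Let $T$ be the plane obtained from $[-\infty,\infty)\times S^1$ by
collapsing the boundary circle. For each $t>0$, the coordinates
$$r=|u|^\epsilon-|v|^\epsilon\,,\qquad \vartheta=\arg w$$
identify the $w$-plane with $T$. Let $h_t:U\to T$ be the resulting
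maps, and $\Q=\Psi(h)$.

Over $r<0$, the sheaf $\Q$ is $Q_{c,b'}$, with coordinate $1/v$. The
function $u$ extends continuously to $t=0$, where it is a proper map
$T\to\cc$ collapsing the disc $r\leq0$. By proper base change, the
direct image of $\Q$ under this map is $Q_{c,b}$. Let $\Q'$ be the
restriction of $\Q$ to $\vartheta=0$, and let $\psi_\pm\Q'$ be its
nearby cycles at $r=0$ from the two sides. We get
\begin{align*}
\varphi_uQ_{c,b}&=\cone\big(Rp_\ast(\Q|_{r\leq0})\to\psi_+\Q'\big)\,,\\
\psi_\infty Q^\natural_{c,b'}&=
\cone\big(Rp_\ast(\Q|_{r<0})\to\psi_-\Q'\big)\,.
\end{align*}

The forms $h_t^\ast dr=\epsilon(|u|^\epsilon+|v|^\epsilon)\,d\log|w|$
and $h_t^\ast d\vartheta=d\arg w$ are orthogonal. Near $r=0$, their
lengths are bounded below, by~(\ref{loj}). So by~(\ref{ss}), neither
$SS(\Q)$ nor $SS(\Q')$ contains $\pm dr$ along $r=0$. Therefore
$$Rp_\ast(\Q|_{r\leq0})\to Rp_\ast(\Q|_{r<0})
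\qquad\text{and}\qquad \Q'|_{r=0}\to\psi_\pm\Q'$$
are isomorphisms. Both cones are thus identified with the cone of
$Rp_\ast(\Q|_{r\leq0})\to\Q'|_{r=0}$.

The construction uses only the function $W$. Decreasing $\epsilon$
merely reparametrizes $T$, continuously up to $t=0$. So the isomorphism
is natural.
\end{pf}

\begin{ex}\label{first}
The centre $c=0$ has no exceptional exponent in $(0,1)$. Indeed, along
an arc with $0<\ord W<1$, the chain rule gives
$\ord dW_0<\ord W_0=\ord W$, and hence $\ord dW<\ord W$. Thus
$\psi_\infty Q^\natural_{0,1}\cong\varphi_M$.
\end{ex}

\subsection{The proof of Theorem~\ref{vanishing}}

Suppose that the cohomology is non-zero for general $L$.

\subsubsection*{Localization to one fibre}

Let $\Sigma\subset M$ be the closed set of points at which
$\liminf|dW|/t=0$. At $x\in\Sigma$, the covector $-dg$ is a limit of
covectors $dW_0/t$. So it lies in the normal cone
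$C_{M/U}\subset T^\ast U$. By~\cite[Section~4]{Beh}, this cone is
Lagrangian: it is the union of the conormal varieties of finitely many
subvarieties of $M$, which do not depend on the chart.

Choose a Whitney stratification of $M$ compatible with these
subvarieties, such that $a$ maps strata submersively to strata of $A$.
Then $x$ is a critical point of $g$ on its stratum, so $a(x)$ is a zero
of $\eta$ on a stratum of $A$. The conormal bundle of such a stratum
has dimension $\dim A$. Hence $a(\Sigma)$ is finite, for general $\eta$.

By generic vanishing~\cite{KW}, the general twist of a perverse sheaf
on $A$ has cohomology in degree zero only. So some simple perverse
constituent $P$ of $Ra_\ast(\varphi_M\otimes\rho)$ has non-zero Euler
characteristic. By the index theorem~\cite{FK}, the graph of a general
$\eta$ meets the characteristic variety of $P$ in a non-empty finite
set. Let $y\in A$ lie under an intersection point, and let $\ell$ be
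the local primitive of $\eta$ with $\ell(y)=0$. Then
$(\varphi_\ell P)_y\neq0$.

Take a small ball $V$ around $y$, containing no other point of
$a(\Sigma)$. The class $\mu(\Omega_t)$ is pulled back from $A$, so it
vanishes on $a^{-1}(V)$. We normalize the charts over $a^{-1}(V)$, in
such a way that $g=\ell\circ a$ on $M_\red$. Let $Y=a^{-1}(y)$. By
Lemma~\ref{support}, the sheaves $\varphi_uQ_{c,b}$ for $b\geq1$, and
$Q^\natural_{c,b}$ for $b>1$, are supported over the compact set $Y$.
Call $(c,b)$ {\em occupied} if
$$R\Gamma(Y,\varphi_uQ_{c,b}\otimes\rho)\neq0\,.$$

\begin{lem}
The disc $(0,1)$ is occupied.
\end{lem}
\begin{pf}
In the coordinate $u'=u-(W-W_0)/t$, the hypersurface $W=tu$ becomes
$W_0=tu'$. So $Q_{0,1}$ is locally a Verdier specialization, and
$Q^\natural_{0,1}$ is monodromic in $u'=u-\ell\circ a$. As its direct
image under $p$ is zero, it is extended by zero across $u'=0$.

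The same then holds for
$\mathcal K=R(a\times1)_\ast(Q^\natural_{0,1}\otimes\rho)$ on
$V\times\cc$. By Example~\ref{first}, the restriction of $\mathcal K$
to $u'=1$ is $Ra_\ast(\varphi_M\otimes\rho)|_V$. Filter the perverse
cohomology sheaves of $\mathcal K$ so that the monodromy around $u'=0$
is scalar on the graded pieces. We find a subquotient
$P'\boxtimes j_!L'$, with $(\varphi_\ell P')_y\neq0$ and $L'$ of rank
one on $\cc^\ast$. By the Thom-Sebastiani theorem~\cite{Mas}, its
vanishing cycles for $u=\ell+u'$ are non-zero. Since $\varphi_u$ is
perverse exact, $\varphi_u\mathcal K\neq0$. This complex is supported
at $y$, and its stalk is $R\Gamma(Y,\varphi_uQ_{0,1}\otimes\rho)$.
\end{pf}

\subsubsection*{Descent to smaller discs}

Cover $Y$ by the interiors of finitely many balls $N$ in normalized
charts. From now on, exceptional means exceptional for one of these.

Let $(c,b)$ be occupied, with $b\geq1$. Then $b\leq k$,
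by~(\ref{gradient}) and Lemma~\ref{support}. Let $b'$ be the least
exceptional exponent of $c$ above $b$, or $k+1$ if there is none. Let
$\mathcal F$ be the direct image of $Q^\natural_{c,b'}\otimes\rho$
under the proper map $Y\times\cc\to\cc$.

By Lemma~\ref{annulus}, the stalk of $\mathcal F$ at large $u$ is
non-zero. This forces $b'\leq k$, so $b'$ is exceptional. On the other
hand, $R\Gamma(\cc,\mathcal F)=0$, because
$Rp_\ast Q^\natural_{c,b'}=0$. So $\mathcal F$ is not locally constant,
and has non-zero vanishing cycles at some $u_0\in\cc$. This says that
$(c+u_0t^{b'},b')$ is occupied.

Starting from $(0,1)$, we obtain infinite sequences
$$1<b_1<b_2<\ldots\leq k\,,\qquad c_j=\sum_{i\leq j}u_it^{b_i}\,,$$
where $b_{j+1}$ is exceptional for $c_j$. By Lemma~\ref{finite},
infinitely many $u_i$ are non-zero. As the $b_i$ are bounded, the least
common denominator $e_j$ of the exponents occurring in $c_j$ tends to
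infinity.

Choose an arc showing that $b_{j+1}$ is exceptional for $c_j$. The
series $c_j$ has $e_j$ Galois conjugates over $\cc((t))$, and any two
of them differ in order at most $b_j$. Since $W$ is holomorphic in $t$,
conjugating the arc gives $e_j$ arcs in the set
$$\{x\in N':|dW|\leq\delta\}\,,\qquad\delta=Ct^{b_{j+1}}\,,$$
for suitable $C$, on which the values of $W$ differ pairwise by at
least a constant times $t^{b_j}$.

The sets $\{|dW|\leq\delta\}$ form a subanalytic family with parameters
$(t,\delta)$, and its constant $\Lambda$ does not depend on $j$. On
each component, $W$ varies by at most $\Lambda\delta$. So, for small
$t$, our arcs lie in different components, and $e_j\leq\Lambda$. This
contradiction proves Theorem~\ref{vanishing}.

\subsection{Conclusions}

\begin{thm}\label{final}
If $M$ has enough sections, there is a local system $\rho$ of finite
order for which (\ref{nonzero}) holds for all $L$, and $M$ persists.
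\end{thm}
\begin{pf}
Let $E$ be the point of Proposition~\ref{hodge}. Choose $G$ such that
$\lambda_G$ has a section which is non-zero at $E$, and take $\rho$ and
$P_0$ from Lemma~\ref{homologous}. For $L\in\Pic^0(A)$, we have on
$M^\sn$
$$K^{1/2}\otimes\rho\otimes a^\ast L\cong
\lambda_G\otimes a^\ast(\theta\otimes L\otimes P_0^{-1})\,.$$
The bundles $\theta\otimes L\otimes P_0^{-1}$ are the translates of the
ample bundle $\theta$. So, for $L$ in a dense open subset of
$\Pic^0(A)$, they have a section which is non-zero at $a(E)$.
Proposition~\ref{hodge} gives~(\ref{nonzero}) for the torsion points of
this subset. These are Zariski dense among all rank one local systems,
so (\ref{nonzero}) holds for all $L$, by semicontinuity.

Suppose that $M$ does not persist. Take an algebraic family of
threefolds over a smooth pointed variety $(S,0)$, versal for $X$. After
an \'etale base change, the relative moduli space has an open and
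closed part with central fibre $M$. Its image is a proper closed
subvariety of $S$. A smooth curve through $0$ with general tangent
direction meets this image only at $0$, locally. So $M$ disappears over
this curve.

The derivatives of $\Omega_t$ span $F^2H^3(X)$ modulo $F^3$. Hence the
linear map $T_0S\to H^0(A,\Omega^1_A)$ which assigns $\eta$ to the
tangent direction is surjective, and $\eta$ is general. Now
Theorem~\ref{vanishing} contradicts~(\ref{nonzero}).
\end{pf}

Theorems~\ref{A} and~\ref{B} follow from Theorem~\ref{final} and
Proposition~\ref{sections}. We close with two examples which show the
limits of the statement.

\begin{ex}
Let $M$ be the family of rulings of a smooth ruled surface in $X$, with
base of genus $h$. Then $\lambda$ has degree $-2$, the intersection
number of a ruling with the surface, and $a^\ast\theta$ has degree
$2h$. The class of a ruling is not free. For $h=1$, the general twist
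of $K^{1/2}$ has no cohomology. This is the case in which Wilson's
curves disappear.
\end{ex}

\begin{ex}
Connected components cannot be replaced by irreducible ones. Let $R$ be
a K3 surface with an Enriques involution $\iota$ and a very ample class
$D\neq\iota^\ast D$. Let $T$ be an elliptic curve, and
$X=(R\times T)/(\iota,-1)$. For smooth $C\in|2D|$ and general $e\in T$,
the curve $C\times e$ has the same class in $X$ as the members of
$|D+\iota^\ast D|$, so its class is free. On a very general deformation
of $X$, the class $D$ is no longer algebraic, and no curve near
$C\times e$ survives. The connected component persists nevertheless:
when $e$ becomes a 2-torsion point, the curve lands in an Enriques
surface, all of whose line bundles deform.
\end{ex}

\end{document}
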